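\documentclass[12pt,a4paper]{article}
\usepackage{hyperref}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{cite}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\leqT{\leq_\mathrm{T}}
\def\IN{\mathbb{N}}
\def\EC{\mathbf{EC}}
\def\NC{\mathbf{NC}}
\def\LC{\mathbf{LC}}
\def\RR{\mathcal{R}}
\def\II{\mathcal{I}}
\def\att{\mathcal{A}}
\def\push{\mathsf{push}}
\def\pop{\mathsf{pop}}
\def\skp{\mathsf{skip}}
\def\inc{\mathsf{inc}}
\def\dec{\mathsf{dec}}
\def\zero{\mathsf{zero}}
\def\shift{\mathsf{shift}}

\title{The Two-Quantifier Theory of the Computably Enumerable Degrees Is Undecidable,\\
Even Below Nearly Computable Numbers}
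\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In this article we show that the $\forall\exists$-theory of the partial order of the
computably enumerable Turing degrees is undecidable.
This settles the case left open between the decidability of the $\exists$-theory,
which goes back to Sacks (1963), and the undecidability of the $\forall\exists\forall$-theory,
due to Lempp, Nies, and Slaman (1998). Sentences with a single existential quantifier suffice.
We also show that it is undecidable whether a finite upper semilattice with some specified
meets can be embedded into the computably enumerable degrees.
Both results remain true for the computably enumerable degrees below any noncomputable real
number that is left-computable and nearly computable in the sense of Hertling and Janicki (2023).
The proof expresses the behaviour of an unreliable stack machine by finitely many joins and meets.
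\end{abstract}

\section{Introduction}
\label{section:intro}

Let $\RR$ be the set of all computably enumerable (c.e.) Turing degrees, ordered by Turing
reducibility. A sentence is called an {\em $\forall\exists$-sentence} if it consists of a block of
universal quantifiers, a block of existential quantifiers, and a quantifier-free formula.
The {\em $\forall\exists$-theory} or {\em two-quantifier theory} of a partial order is the set of
all $\forall\exists$-sentences in the language $\{\leq\}$ that are true in it.
The $\exists$-theory of $\RR$ is decidable because every finite partial order can be embedded into
$\RR$; see Sacks~\cite{Sac63}. Harrington and Shelah~\cite{HS82} showed that the full theory is
undecidable, and Lempp, Nies, and Slaman~\cite{LNS98} showed this for the
$\forall\exists\forall$-theory. Whether the $\forall\exists$-theory of $\RR$ is decidable is a
long-standing question; see~\cite{MNS04,LLS06}.

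The answer is positive for the Turing degrees as a whole
(Shore and Lerman; see~\cite[Section VII.4]{Ler83}),
for the degrees below $\mathbf{0}'$~\cite{LS88},
and for the c.e.\ weak truth-table degrees~\cite{AFLL96}.
For $\RR$, Slaman and Soare~\cite{SS01} decided an important fragment, the extension of embeddings
problem. Another fragment asks which finite lattices can be embedded into $\RR$.
Not all of them can~\cite{LS80,LL97}, and Lerman~\cite{Ler00} found a $\Pi^0_2$ criterion for a
large class. Lempp, Lerman, and Solomon~\cite{LLS06} considered finite upper semilattices in which
only some meets are specified, called quasilattices, and showed that embeddability is decidable
when at most two meets are specified.
In the negative direction, Miller, Nies, and Shore~\cite{MNS04} proved that the
$\forall\exists$-theory of $\RR$ becomes undecidable if one adds function symbols for the join and
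for a total extension of the meet. Their proof uses the fact that finitely many degrees can generate
infinitely many under these functions. This is not available in the language $\{\leq\}$.

In this article we show that the $\forall\exists$-theory of $(\RR,\leq)$ and the embedding problem
for finite quasilattices are both undecidable. In fact, they are undecidable already in
initial segments of $\RR$ that arise in computable analysis.
Hertling and Janicki~\cite{HJ23} call a real number {\em nearly computable} if it is the limit of a
computable sequence of rational numbers in which, along every computable subsequence, the
differences of consecutive terms tend to $0$ computably.
By a theorem of Downey and LaForte~\cite{DL02} such a number can be left-computable without being
computable. Nearly computable numbers are weak oracles: none of them computes a promptly simple
set~\cite[Theorem 9.3]{HJ23}. But the approximation of a noncomputable one has to cross some
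intervals in very many small steps, and we use these steps as a clock for a machine.
In this way we obtain both undecidability results below every noncomputable number that is
left-computable and nearly computable.

The following section fixes notation and states the known results that we use.
In Section~\ref{section:programs} we introduce nondeterministic stack programs that cannot inspect
their stacks and can be reset at any moment. We show that it is undecidable whether such a program
can always get rid of all letters of a certain kind.
In Section~\ref{section:conditions} we associate with each program finitely many join and meet
conditions and deduce the main results from two propositions about them.
The first one, proved in Section~\ref{section:trapped}, says that the conditions force one
additional Turing reduction if the program can get trapped.
The second one says that otherwise they do not. Its combinatorial part is treated in
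Section~\ref{section:plans}, and the priority construction is carried out in
Section~\ref{section:construction}.

\section{Preliminaries}
\label{section:prelim}

For background on c.e.\ sets and tree constructions see Soare~\cite{Soa87}.
Let $\Phi_0,\Phi_1,\ldots$ be a standard list of the Turing functionals.
An {\em ideal} of $\RR$ is a nonempty subset that is closed downwards and under joins.

We shall consider families $(X_g)_{g\in G}$ of c.e.\ sets with a finite index set $G$.
For $S\subseteq G$ let $X_S$ be the join of the sets $X_g$ with $g\in S$.
The {\em use} of a halting computation with oracle $X_S$ is the least $u$ such that all its
queries ``$m\in X_g$?'' satisfy $m<u$. A suffix $[s]$ refers to the approximation at the beginning of
stage $s$. For $r\leq s$ we say that {\em $S$ is stable below $u$ from $r$ to $s$} if
\[ X_g[r]\upharpoonright u = X_g[s]\upharpoonright u \quad\text{for all } g\in S . \]

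Let $\EC$, $\LC$, and $\NC$ be the sets of computable, left-computable, and nearly computable real
numbers, respectively. Here a number is left-computable if it is the limit of a strictly increasing
computable sequence of rational numbers. The Turing degree of such a number is c.e.
We need two facts about nearly computable numbers. The second one rests on the main result
of Downey and LaForte~\cite{DL02}.

\begin{proposition}[{Hertling and Janicki~\cite[Proposition 7.2, Theorem 7.3]{HJ23}}]
\label{prop:HJ}
\leavevmode
\begin{enumerate}
\item
Let $(q_s)_s$ be a strictly increasing computable sequence of rational numbers with limit in $\NC$,
and let $r:\IN\to\IN$ be strictly increasing and computable.
Then there is a computable function $\mu:\IN\to\IN$ with
$q_{r(m+1)}-q_{r(m)}\leq 2^{-p}$ whenever $m\geq\mu(p)$.
\item
The set $(\LC\cap\NC)\setminus\EC$ is not empty.
\end{enumerate}
\end{proposition}

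For tuples $w,w'$ of words we write $w'\sqsubseteq w$ if each component of $w'$ arises from the
corresponding component of $w$ by deleting some letters.

\begin{lemma}[Higman~\cite{Hig52}]
\label{lemma:Higman}
If $\Sigma_0,\ldots,\Sigma_d$ are finite alphabets then every subset of
$\Sigma_0^*\times\cdots\times\Sigma_d^*$ has only finitely many $\sqsubseteq$-minimal elements.
\end{lemma}

A {\em counter machine} is a deterministic finite-state machine with counters $1,\ldots,d$,
where $d\geq1$, all of them initially $0$. Depending on its state it halts, or increments a counter,
or branches according to whether a counter is $0$ and decrements the counter if it is not.
We call the machine {\em unbounded} if the sum of its counters takes arbitrarily large values.

\begin{lemma}
\label{lemma:Minsky}
The set of unbounded counter machines is not c.e.
\end{lemma}

\begin{proof}
The set of counter machines that do not halt is not c.e.; see Minsky~\cite{Min67}.
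Add a new counter that is incremented after every step.
The new machine is unbounded if, and only if, the old one does not halt.
\end{proof}

\section{Stack Programs}
\label{section:programs}

Joins and meets will allow us to force that certain letters are written and that they stay in place.
They will not allow us to check that a letter is absent. The following machine model
reflects this.

\begin{definition}
\label{definition:program}
A {\em stack program} consists of pairwise disjoint, finite, nonempty alphabets
$\Sigma_0,\ldots,\Sigma_d$, some of whose letters are {\em marked}, and a finite directed graph
without loops on a set $E$ of at least two {\em instructions}.
Each instruction has the form $\skp$, $\push\,c$, or $\pop\,c$, for a letter $c$;
different instructions may have the same form. We write $N(e)$ for the set of successors of $e\in E$.
We require the following.
\begin{enumerate}
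\item[(a)]
There is a distinguished $\skp$ instruction $\rho$, the {\em reset}, with $\rho\in N(e)$ for all $e\neq\rho$.
\item[(b)]
Every predecessor of a $\pop$ instruction is a $\skp$ instruction other than $\rho$.
\item[(c)]
For every letter $c$ there is an instruction of the form $\push\,c$.
\end{enumerate}
\end{definition}

A {\em configuration} is a pair $(e,w)$ with $e\in E$ and
$w=(w_0,\ldots,w_d)\in\Sigma_0^*\times\cdots\times\Sigma_d^*$.
Here $e$ is the instruction executed last, and $w_i$ is stack $i$, read from bottom to top.
In one step the program chooses some $f\in N(e)$ and passes to $(f,w')$, where $w'$ is obtained by
executing $f$. The instruction $\skp$ does nothing. For $c\in\Sigma_i$, the instruction $\push\,c$
appends $c$ to $w_i$, and $\pop\,c$ deletes the longest suffix of $w_i$ that lies in $\{c\}^*$.
Note that $\pop\,c$ can be executed also if $w_i$ does not end with $c$. Then it has no effect.

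\begin{definition}
A configuration is {\em clean} if its stacks contain no marked letter.
It is {\em trapped} if no clean configuration can be reached from it in zero or more steps.
A stack program is {\em cleanable} if none of its configurations is trapped.
\end{definition}

The next proof uses a budget that shrinks only after a faultless simulation.
This idea comes from the theory of lossy and incrementing counter machines;
see Mayr~\cite{May03} and Demri and Lazi\'c~\cite{DL09}.
As our programs have no zero tests, we replace a zero test by writing a letter
that adds to the budget if the counter is not zero.

\begin{theorem}
\label{theorem:cleanable}
From a counter machine $M$ one can compute a stack program that is cleanable if, and only if,
$M$ is unbounded.
\end{theorem}

\begin{proof}
Let $M$ have the counters $1,\ldots,d$. For $0\leq i\leq d$ the alphabet $\Sigma_i$ consists of a
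{\em separator} $\circ_i$, a {\em unit} $\bullet_i$, and a {\em seal} $\square_i$.
The marked letters are the units. We use the abbreviations
\begin{align*}
 \inc(i) &:= \push\,\circ_i;\ \push\,\bullet_i, &
 \dec(i) &:= \pop\,\bullet_i;\ \pop\,\circ_i, \\
 \zero(i) &:= \push\,\circ_i;\ \push\,\square_i, &
 \shift(i,j) &:= \inc(j);\ \dec(i) \qquad (i\neq j).
\end{align*}
After $\rho$ the program performs a {\em repair}: it executes $\inc(i)$ for an arbitrary $i$ and
then $\pop\,c$ for an arbitrary letter $c$ of any of the alphabets. After that it performs one {\em round} after another.
A round has five parts.
\begin{enumerate}
\item
Execute $\zero(1),\ldots,\zero(d)$.
\item
Simulate any finite number of steps of $M$, beginning in the initial state of $M$.
An increment of counter $i$ is simulated by $\shift(0,i)$.
At a test of counter $i$, either execute $\zero(i)$ and take the branch for the value $0$,
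or execute $\shift(i,0)$ and take the other branch.
\item
Execute $\zero(0)$.
\item
Execute any finite number of operations $\shift(i,0)$ with $i\geq1$.
\item
Execute $\dec(0)$.
\end{enumerate}
We represent the branching points by $\skp$ instructions, put a new $\skp$ instruction in front of
every $\pop$ instruction, and add an edge from every instruction other than $\rho$ to $\rho$.
This gives a stack program.

Let us assume that $M$ is unbounded, and let us start in an arbitrary configuration.
By resets and repairs we first empty stack $0$, using $\inc(1)$, and then empty the stacks
$1,\ldots,d$, using $\inc(0)$. Say that stack $i$ has {\em value} $m$ if it lies in
$(\circ_i\square_i)^*(\circ_i\bullet_i)^m$. Now the values are $(m,0,\ldots,0)$ for some $m$.
The operation $\inc$ raises a value by $1$, the operation $\dec$ lowers a positive value by $1$,
and $\zero$ preserves the value $0$. If $m>0$ then we perform a round in which we follow the true
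computation of $M$ until the sum of its counters reaches $m$, and in which we shift all units back
to stack $0$ in Part~4. This round ends with the values $(m-1,0,\ldots,0)$.
After $m$ rounds the configuration is clean.

Now let us assume that the sum of the counters of $M$ is always less than $n$.
We show that the configuration $(\rho,w)$ with $w_0=(\circ_0\bullet_0)^n$ and with all other stacks
empty is trapped. In any run from it, every unit and every seal lies directly on a separator.
Hence, one $\pop$ instruction removes at most one unit or seal.
The {\em weight} of a stack is $0$ if the stack contains no unit. Otherwise it is the number of
units and seals from the lowest unit upwards, this unit included.
Pushing a unit raises the weight by $1$. Pushing a seal raises a positive weight by $1$ and
preserves the weight $0$. Popping a unit or a seal lowers the weight by $0$ or $1$,
and separators do not matter.

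Therefore, during a repair, a $\shift$, or a $\zero$, the total weight of all stacks never falls
below its value at the start of that operation, whether or not the operation is interrupted by a reset.
Call a completed $\shift$ or $\zero$ {\em exact} if it does not change the total weight.
If $\zero(i)$ is exact then stack $i$ has weight $0$. If $\shift(i,j)$ is exact then it lowers the
weight of stack $i$ by $1$ and raises that of stack $j$ by $1$.

Suppose that in some run the total weight falls below $n$. This happens first in Part~5 of some
round, and just before it the total weight is $n$. The round began with total weight at least $n$.
So it began with total weight $n$, and all operations in its Parts 1--4 were exact.
After Part~1 the stacks $1,\ldots,d$ had weight $0$. Consequently, Part~2 followed the true
computation of $M$, with these weights as counter values. By Part~3, stack $0$ had weight $0$ at the
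end of Part~2. Thus, the sum of the counters of $M$ reached $n$, a contradiction.
So the total weight is always at least $n\geq1$, and no clean configuration is reached.
\end{proof}

\section{Join and Meet Conditions for a Stack Program}
\label{section:conditions}

Let us fix a stack program. We introduce a finite set of symbols
\[ G:=\{a\}\cup Z\cup\{v_e,v'_e ~:~ e\in E\}, \quad\text{where } Z:=\{z_e,z'_e ~:~ e\in E\} . \]
For $e\in E$, $y\in Z$, and nonempty $F\subseteq E$ let
\begin{align*}
 W_{y,e} &:= \{y,z_e,z'_e\}\cup\{v_f,v'_f ~:~ f\neq e\}, &
 W_{y,F} &:= \bigcap_{f\in F} W_{y,f}, \\
 C_e &:= \{z_e,z'_e\}\cup\{v_f ~:~ f\in N(e)\} .
\end{align*}
If $e$ has the form $\push\,c$ then let
\[ L_e:=\{z_e,z'_e\}\cup\{v_f ~:~ f \text{ has the form } \pop\,c\} . \]
Note that $C_e$ and $L_e$ are subsets of $W_{y,e}$, for every $y$, and that $W_{y,E}=\{y\}$.
The following pairs $(S,g)$ are called {\em rules}, with {\em premise} $S$ and {\em conclusion} $g$:
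\begin{enumerate}
\item[(R1)]
$(C_e,v_f)$, if $f\notin N(e)\cup\{e\}$,
\item[(R2)]
$(L_e,v_f)$, if $e$ has the form $\push\,c$ and $f$ has the form $\pop\,c'$, where $c$ and $c'$
are different letters of the same alphabet,
\item[(R3)]
$(L_e,a)$, if $e$ has the form $\push\,c$ with a marked letter $c$.
\end{enumerate}

\begin{definition}
A family $(X_g)_{g\in G}$ of c.e.\ sets is a {\em solution} for the program if it satisfies the
following conditions.
\begin{enumerate}
\item[(J)]
$X_g\leqT X_S$, for every rule $(S,g)$.
\item[(M)]
For all $y\in Z$ and all nonempty $F\subseteq E$, every c.e.\ set that is Turing reducible to
$X_{W_{y,e}}$ for all $e\in F$ is Turing reducible to $X_{W_{y,F}}$.
\end{enumerate}
A solution is {\em trivial} if $X_a\leqT X_Z$.
\end{definition}

The reader should think of a change of $X_{v_e}$ as an execution of $e$.
Such a change affects $X_{W_{y,f}}$ for all $f\neq e$. So, in view of (M), an initial segment of
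$X_{W_{y,e}}$ has to be preserved. This preserves initial segments of $X_{C_e}$ and, for a $\push$
instruction, of $X_{L_e}$. The first one records the state of the program: by (R1) it blocks all
other instructions that may not follow $e$. The second one is a letter on a stack: by (R2) it
protects the letters beneath it, and by (R3) it prevents a change of $X_a$ if it is marked.
The symbols $v'_e$ serve only to make the meets for $F\neq E$ exact.

\begin{proposition}
\label{prop:trivial}
If the program is not cleanable then every solution is trivial.
\end{proposition}

\begin{proposition}
\label{prop:nontrivial}
If the program is cleanable and $\alpha\in(\LC\cap\NC)\setminus\EC$ then there exists a nontrivial
solution with $X_G\leqT\alpha$.
\end{proposition}

Before proving these propositions we deduce the main results.
A {\em quasilattice} is an upper semilattice together with a set of specified pairs of elements,
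each of which has an infimum. An {\em embedding} of a quasilattice is an injective map that preserves
all binary joins and the infima of the specified pairs.

\begin{theorem}
\label{theorem:main}
Let $\II$ be an ideal of $\RR$ that contains the degree of a noncomputable number which is
left-computable and nearly computable.
\begin{enumerate}
\item
The $\forall\exists$-theory of $(\II,\leq)$ is undecidable. This holds even if only sentences with
a single existential quantifier are admitted.
\item
The set of finite quasilattices that can be embedded into $\II$ is not c.e., hence, undecidable.
\end{enumerate}
\end{theorem}

\begin{proof}
Given a counter machine $M$, compute the program of Theorem~\ref{theorem:cleanable}.
By the two propositions, $M$ is unbounded if, and only if, this program has a nontrivial solution
whose degrees lie in $\II$.

For the first assertion take a variable $p_S$ for every nonempty $S\subseteq G$, write $p_g$ for
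$p_{\{g\}}$, and take one further variable $x$. Let $\psi$ be the conjunction of the formulas
\begin{align*}
 & p_S\leq x \ \leftrightarrow\ \textstyle\bigwedge_{g\in S}\, p_g\leq x
    && \text{for nonempty } S\subseteq G, \\
 & p_g\leq p_S && \text{for all rules } (S,g), \\
 & \bigl(\textstyle\bigwedge_{e\in F}\, x\leq p_{W_{y,e}}\bigr) \ \to\ x\leq p_{W_{y,F}}
    && \text{for } y\in Z \text{ and nonempty } F\subseteq E, \\
 & \neg\,(p_a\leq p_Z) .
\end{align*}
An ideal contains the join and all c.e.\ lower bounds of any finitely many of its elements.
Hence, $(\exists (p_S)_S)(\forall x)\,\psi$ holds in $\II$ exactly if there is a nontrivial solution
with degrees in $\II$. Thus, $(\forall (p_S)_S)(\exists x)\,\neg\psi$ holds in $\II$ exactly if $M$ is
not unbounded. Now apply Lemma~\ref{lemma:Minsky}.

For the second assertion note that (M) is equivalent to the statement that, for all $y$ and all nonempty $F,F'$,
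the degree of $X_{W_{y,F\cup F'}}$ is the infimum of the degrees of $X_{W_{y,F}}$ and $X_{W_{y,F'}}$.
Up to isomorphism there are only finitely many upper semilattices generated by a family
$(p_g)_{g\in G}$, and we can list them. Write $p_S$ for the join of the $p_g$ with $g\in S$.
Keep those semilattices in which $p_g\leq p_S$ for all rules $(S,g)$, in which $p_a\not\leq p_Z$, and in which
$p_{W_{y,F\cup F'}}$ is always the infimum of $p_{W_{y,F}}$ and $p_{W_{y,F'}}$, and specify these pairs.
Then $M$ is unbounded if, and only if, one of the resulting quasilattices can be embedded into $\II$.
Again the assertion follows from Lemma~\ref{lemma:Minsky}.
\end{proof}

\begin{corollary}
\label{cor:main}
The $\forall\exists$-theory of $(\RR,\leq)$ is undecidable. The same is true of the embedding problem
for finite quasilattices into $\RR$, and of the $\exists$-theory of $\RR$ in the language with order,
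join, and the ternary relation ``$z$ is the infimum of $x$ and $y$''.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:HJ}.2 the theorem applies to $\II=\RR$.
The embeddability of a finite quasilattice is expressed by an existential sentence of the larger language.
\end{proof}

\section{Trapped Configurations and Turing Reductions}
\label{section:trapped}

In this section we prove Proposition~\ref{prop:trivial}. We follow the enumeration of a solution and
read off a run of the program. Surrounding a number by several layers of uses is a familiar device in
nonembedding proofs; see Downey and Greenberg~\cite{DG20}.
We need one layer for each level of a stack. As the number of layers has to be finite, we first
bound the height of the stacks.

\begin{lemma}
\label{lemma:height}
There is a number $h\geq 1$ such that for every trapped configuration $(e,w)$ there is a trapped
configuration $(e,w')$ with $w'\sqsubseteq w$ all of whose stacks have length at most $h$.
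\end{lemma}

\begin{proof}
For each $e$ apply Lemma~\ref{lemma:Higman} to the set of all $w$ such that $(e,w)$ is trapped.
Let $h$ bound the lengths of the words in the minimal elements.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trivial}]
Let the program not be cleanable, and let $(X_g)_{g\in G}$ be a solution.
Every configuration that can be reached from a trapped one is trapped.
In particular, there is a trapped configuration of the form $(\rho,w)$.
Let $h$ be as in Lemma~\ref{lemma:height}, and let $k:=h+1$.
We fix enumerations of the sets $X_g$ and, for each rule $(S,g)$, a reduction of $X_g$ to $X_S$.
The following definitions depend on a number $x$ and are computable uniformly in $x$.

\medskip\noindent
{\em Layers.}
We select an increasing sequence of stages of the enumeration, which we rename $0,1,2,\ldots$,
and we define numbers $u_0(s)\leq\ldots\leq u_k(s)$. Put $u_j(-1):=0$.
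The selected stage $s$ is the first stage after the previously selected one at which the following
recursion succeeds. Let $u_0(s):=x+1$. For $j=1,\ldots,k$ check that, for every rule $(S,g)$,
the fixed reduction currently halts on all inputs less than $u_{j-1}(s)$ and yields the current values
of $X_g$. Let $u_j(s)$ be the maximum of $u_{j-1}(s)$, $u_j(s-1)$, and the uses of these computations.

The recursion succeeds at all sufficiently late stages, because the reductions are total and correct
and the oracles are c.e. Each function $u_j$ is nondecreasing. It is also bounded, by induction on $j$:
once $u_{j-1}$ is constant, only finitely many computations matter, and they eventually settle.
For every rule $(S,g)$, for $1\leq j\leq k$, and for $r\leq s$ we have:
\begin{equation}
\label{eq:layer}
\begin{array}{l}
 \text{if $S$ is stable below $u_j(r)$ from $r$ to $s$} \\
 \text{then $\{g\}$ is stable below $u_{j-1}(r)$ from $r$ to $s$.}
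\end{array}
\end{equation}
Indeed, the computations seen at $r$ are still present at $s$, and at both stages they agree with $X_g$.

\medskip\noindent
{\em Common lower bounds.}
Let $o\in\IN$ be a starting stage. For $y\in Z$, $f\in E$, and $s\geq o$ we define $b_{y,f}(o):=o$ and
\[ b_{y,f}(s+1):=\begin{cases}
   b_{y,f}(s) & \text{if $W_{y,f}$ is stable below $u_k(b_{y,f}(s))$ from $b_{y,f}(s)$ to $s+1$}, \\
   s+1 & \text{otherwise}.
   \end{cases} \]
Let $H_y$ be the set of all pairs $(x,o)$ for which there is an $s\geq o$ such that
$b_{y,f}(s+1)=s+1$ for all $f\in E$ simultaneously. This set is c.e.

We have $H_y\leqT X_{W_{y,f}}$, for every $f$. Given $(x,o)$, use the oracle to search for an $s\geq o$
such that $X_g[s]$ is correct below $u_k(b_{y,f}(s))$, for all $g\in W_{y,f}$.
There is one because $u_k$ is bounded. From $s$ on $b_{y,f}$ is constant. So it suffices to inspect
the stages up to $s$. Now (M) with $F=E$ gives $H_y\leqT X_y$.

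If $o$ is so large that all sets $X_g$ have settled below $\max_s u_k(s)$ then $(x,o)$ lies in no $H_y$.
Therefore, given $x$, with oracle $X_Z$ we can find an $o$ such that
\begin{equation}
\label{eq:no-collapse}
 (x,o)\notin H_y \quad\text{for all } y\in Z .
\end{equation}
We claim that for any such $o$ we have $X_a(x)=X_a[o](x)$. This will show $X_a\leqT X_Z$.

\medskip\noindent
{\em The simulation.}
Let us fix $x$ and $o$ with \eqref{eq:no-collapse}. For each $s\geq o$ we define a trapped
configuration $(e,w)$ with stacks of length at most $h$ and a stage $t$ with $o\leq t\leq s$.
To every occurrence of a letter $c$ in $w$ we attach a {\em source}, which is an instruction of the form
$\push\,c$, and a {\em date} in $\{o,\ldots,t\}$. Heights in a stack are counted from $1$ at the bottom.
We maintain the following conditions.
\begin{enumerate}
\item[(I)]
$t\leq b_{y,f}(s)$, for all $y$ and $f$.
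\item[(II)]
$C_e$ is stable below $u_k(t)$ from $t$ to $s$.
\item[(III)]
On each stack the dates are nondecreasing from bottom to top. If an occurrence has height $j$,
source $f$, and date $r$ then $L_f$ is stable below $u_j(r)$ from $r$ to $s$.
\item[(IV)]
If $e$ has the form $\pop\,c$ then no stack ends with $c$.
\end{enumerate}
For $s=o$ take a trapped configuration $(\rho,w)$ with stacks of length at most $h$.
Let $t$ and all dates be $o$, and choose the sources by Definition~\ref{definition:program}(c).

Let the data for $s$ be given. We define the data $(e',w')$ and $t'$ for $s+1$.
By \eqref{eq:no-collapse}, for every $y$ there is an $f$ with $b_{y,f}(s+1)=b_{y,f}(s)$.
Since $y\in W_{y,f}$, Condition (I) shows that $Z$ is stable below $u_k(t)$ from $s$ to $s+1$.

{\em Case 1: $C_e$ is stable below $u_k(t)$ from $t$ to $s+1$.}
Let $(e',w'):=(e,w)$ and $t':=t$. Conditions (I) and (II) remain true.
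By the case assumption, (R1), and \eqref{eq:layer}, the set $\{v_f : f\neq e\}$ is stable below
$u_h(t)$ from $t$ to $s+1$.

{\em Case 2: otherwise.}
Then there is an $e'\in N(e)$ such that $X_{v_{e'}}$ changes below $u_k(t)$ between $s$ and $s+1$.
By (I) we obtain $b_{y,f}(s+1)=s+1$, for all $y$ and all $f\neq e'$.
By \eqref{eq:no-collapse} it follows that $b_{y,e'}(s+1)=b_{y,e'}(s)$, for all $y$. Let
\[ t':=\min\{b_{y,e'}(s) ~:~ y\in Z\} . \]
Then $t\leq t'\leq s$, and for a $y$ attaining the minimum
\begin{equation}
\label{eq:held}
 \text{$W_{y,e'}$ is stable below $u_k(t')$ from $t'$ to $s+1$.}
\end{equation}
So (I) and (II) hold for $s+1$. Let $w'$ be obtained from $w$ by executing $e'$.

In both cases $(e',w')$ is trapped and satisfies (IV), we have $t'\leq s$, and
\begin{equation}
\label{eq:others}
 \text{$Z\cup\{v_f : f\neq e'\}$ is stable below $u_h(t)$ from $s$ to $s+1$.}
\end{equation}
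We check (III) at $s+1$ for an occurrence in $w$ that is still present in $w'$.
Let it have height $j$, source $f$, and date $r$. If $v_{e'}\notin L_f$ then \eqref{eq:others} suffices,
as $u_j(r)\leq u_h(t)$. Otherwise it is an occurrence of a letter $c$, and $e'$ has the form $\pop\,c$.
By (IV) its stack in $w'$ ends with an occurrence of another letter, with height $j^*>j$, source $f^*$,
and date $r^*\geq r$. As $v_{e'}\notin L_{f^*}$, we know already that this top occurrence satisfies (III) at $s+1$.
The pair $(L_{f^*},v_{e'})$ is a rule of type (R2). By \eqref{eq:layer} the set $\{v_{e'}\}$ is stable
below $u_{j^*-1}(r^*)\geq u_j(r)$ from $r^*\leq s$ to $s+1$. Together with \eqref{eq:others} this proves (III)
for the given occurrence.

If we are in Case 2 and $e'$ is a $\push$ instruction then we give the new occurrence the source $e'$ and the date $t'$.
Its height is at most $k$, so (III) follows from \eqref{eq:held}. In this situation we then use
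Lemma~\ref{lemma:height} to delete letters until the stacks have length at most $h$ again, keeping the
configuration trapped. Deleting letters can only lower the heights of the other occurrences, so (III) is
preserved, and (IV) is void. This completes the induction.

Finally, consider any $s\geq o$. The configuration for $s+1$ is trapped, so it contains a marked letter.
The date of this occurrence is at most $s$. By (III), (R3), and \eqref{eq:layer}, the set $X_a$ does
not change below $x+1$ between $s$ and $s+1$. Hence, $X_a(x)=X_a[o](x)$.
\end{proof}

\section{Plans}
\label{section:plans}

We turn to Proposition~\ref{prop:nontrivial}. In this section we describe a finite schedule for putting
one number into $X_a$ while preserving an initial segment of $X_Z$ and respecting all joins and meets.
Schedules of this kind underlie the pinball method for lattice embeddings; compare~\cite{Ler00,LLS06}.

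A set $\lambda\subseteq G$ is {\em closed} if $S\subseteq\lambda$ implies $g\in\lambda$, for every rule $(S,g)$.
Let $n\geq1$. We start with {\em positions} $1,\ldots,n$, each of which has the {\em label} $G$.
A {\em move} appends one new position with a closed label and then performs at most one cut.
The {\em cut} $(g,i_0)$, for $g\in G$ and an existing position $i_0$, deletes $g$ from the labels of all
positions $i\geq i_0$. Let $\lambda^j_i$ be the label of position $i\leq n+j$ after $j$ moves.

\begin{definition}
An {\em $n$-plan} is a finite sequence of moves with the following properties.
\begin{enumerate}
\item[(P1)]
If move $j$ performs the cut $(g,i_0)$ and $(S,g)$ is a rule then $S\not\subseteq\lambda^j_i$
for all $i>i_0$, and also for $i=i_0$ if $i_0>n$.
\item[(P2)]
If $W_{y,F}\subseteq\lambda^j_i$ then there are an $e\in F$ and a position $i'\geq\max\{i,n\}$
with $W_{y,e}\subseteq\lambda^j_{i'}$.
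\item[(P3)]
No cut deletes an element of $Z$, and the last move performs the cut $(a,1)$.
\end{enumerate}
\end{definition}

\begin{lemma}
\label{lemma:plan}
If the program is cleanable then for every $n\geq1$ an $n$-plan exists and can be computed from $n$.
\end{lemma}

\begin{proof}
It suffices to prove existence, as we can then search for a plan.
Let stack $i$ consist of $n$ copies of a word that lists all letters of $\Sigma_i$.
Starting from these stacks and from $e_0:=\rho$, some sequence of instructions $e_1,\ldots,e_K$ leads to a
clean configuration. The plan has phases $l=0,\ldots,K$. In phase $l$, with $e:=e_l$, we do the following.
\begin{enumerate}
\item
For each $y\in Z$ we append the label $W_{y,e}\cup\{a\}$. These positions form {\em group $l$}.
\item
We append $\emptyset$ and perform the cut $(v'_e,1)$.
\item
We append $\emptyset$ and perform a cut $(v_e,i_0)$, with $i_0$ as specified below.
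\end{enumerate}
After phase $K$ we append $\emptyset$ and perform the cut $(a,1)$. Then (P3) holds.
The empty set is closed. The set $W_{y,e}\cup\{a\}$ contains both $z_f$ and $z'_f$ only for $f=e$.
So the only premises that it can include are $C_e$ and $L_e$, and it is closed as well.
No rule has the conclusion $v'_e$. Hence, the cuts $(v'_e,1)$ satisfy (P1).

We assign positions to the occurrences of letters in the run.
An initial occurrence in the $i$-th of the $n$ copies gets the position $i$.
An occurrence pushed by $e_l$ gets all positions of group $l$.
So, of two occurrences on one stack the higher one has the larger positions, unless both have the same
position $i\leq n$. We show that the following holds after phase $l$.
\begin{enumerate}
\item[(i)]
If the label of position $i$ includes $C_f$ then $f=e_l$, and if $l>0$ then $i$ lies in group $l$.
\item[(ii)]
If the label of position $i$ includes $L_f$, where $f$ has the form $\push\,c$, then $i$ is assigned to
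an occurrence of $c$ in the configuration reached after $e_l$.
\end{enumerate}
In phase $0$ let $i_0:=1$. No rule has the conclusion $v_\rho$, so (P1) holds.
We have (i) because $v_\rho\in C_f$ for all $f\neq\rho$, and (ii) by the choice of the initial stacks.

Consider a phase $l>0$ and $e=e_l$. Since $e\in N(e_{l-1})$, neither $(C_{e_{l-1}},v_e)$ nor $(C_e,v_e)$
is a rule of type (R1). So by (i) only rules of type (R2) can obstruct the cut $(v_e,i_0)$.
If $e$ is not a $\pop$ instruction then there are none, and we let $i_0:=1$.
As $v_e\in C_{e_{l-1}}$, the cut establishes (i), and (ii) is clear.

Let $e$ have the form $\pop\,c$. Let $p$ be the largest position assigned to the top occurrence on the
stack of $c$ after the execution of $e$, and let $p:=0$ if this stack is then empty. We set
\[ i_0:=\begin{cases} p & \text{if } 1\leq p\leq n, \\ p+1 & \text{otherwise}. \end{cases} \]
The occurrences of letters other than $c$ on this stack are not removed by $e$.
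So by (ii) the premises of the rules of type (R2) with conclusion $v_e$ appear only at positions $i\leq p$.
This gives (P1). The removed occurrences have only positions $i\geq i_0$, and $v_e\in L_f$ for every $f$ of the
form $\push\,c$. This gives (ii). By Definition~\ref{definition:program}(b), $e_{l-1}$ is a $\skp$ instruction
and $l-1>0$. So group $l-1$ lies beyond all assigned positions and is reached by the cut. This gives (i).

After phase $K$ the configuration is clean. By (ii) no label includes the premise of a rule of type (R3).
Thus, the final cut satisfies (P1).

It remains to check (P2). Let $W_{y,F}\subseteq\lambda^j_i$. Then $y\in\lambda^j_i$, so $i\leq n$ or $i$
lies in a group. Note also that $v'_e\notin\lambda^j_i$ implies $e\in F$.
Let $l$ be the last phase whose cut $(v'_{e_l},1)$ occurs among the first $j$ moves, and let $l:=-1$ if there is none.
The labels in the groups $l'\geq l$ have not lost any element other than $a$.
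If $i$ lies in such a group $l'$ then $e_{l'}\in F$ and $W_{y,e_{l'}}\subseteq\lambda^j_i$, and we take $i':=i$.
If $l=-1$ and $i\leq n$ then we take $i':=n$, whose label is still $G$.
In the remaining case $l\geq0$, and $i$ precedes group $l$. Then $v'_{e_l}\notin\lambda^j_i$, so $e_l\in F$,
and group $l$ has a position whose label includes $W_{y,e_l}$.
\end{proof}

\section{A Solution Below a Nearly Computable Number}
\label{section:construction}

This section contains the proof of Proposition~\ref{prop:nontrivial}.
We carry out plans on a tree of strategies as in the usual construction of a minimal pair; see~\cite{Soa87}.
Every move needs a permission from $\alpha$, and between two moves the strategy has to be visited.
Near computability provides permissions that are spread out in this way.
A connection between presentations of left-computable numbers, multiple permitting, and lattice embeddings
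was found earlier by Downey and Greenberg~\cite{DG20}.

Let the program be cleanable, let $\alpha\in(\LC\cap\NC)\setminus\EC$, and let $(q_s)_s$ be a strictly
increasing computable sequence of rational numbers converging to $\alpha$. Note that $\alpha$ is irrational.
Besides (J) and $X_G\leqT\alpha$ we satisfy the requirements
\begin{align*}
 \mathcal{D}_i &:\ X_a\neq\Phi_i(X_Z), \\
 \mathcal{M}_i &:\ \text{if the functions $\Phi_{p_e}(X_{W_{y,e}})$, for $e\in F$, are total and equal} \\
   &\quad\ \text{then this function is computable from $X_{W_{y,F}}$},
\end{align*}
where $(y,F,(p_e)_{e\in F})$ is the $i$-th entry in an effective list of all triples with $y\in Z$,
$\emptyset\neq F\subseteq E$, and $p_e\in\IN$. The requirements $\mathcal{M}_i$ imply (M).
Computations at stage $s$ have use at most $s$. Let $\ell_i(s)$ be the largest $l\leq s$ such that, for each
$m<l$, the computations $\Phi_{p_e}(X_{W_{y,e}};m)[s]$, for $e\in F$, halt with a common value.

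{\em Nodes} are binary strings. We define a node $\pi_s$ of length $s$, and we call $s$ a {\em $\sigma$-stage}
if $\sigma$ is a prefix of $\pi_s$. If $s$ is a $\sigma$-stage and $i=|\sigma|<s$ then $s$ is a
$\sigma0$-stage if $\ell_i(s)>\ell_i(r)$ for all $\sigma$-stages $r<s$, and a $\sigma1$-stage otherwise.
A node is {\em stronger} than another one if it is a proper prefix of it or lies to the left of it, where
$0$ is left of $1$. The {\em true path} is the leftmost infinite path all of whose nodes $\sigma$ have infinitely
many $\sigma$-stages.

A node $\sigma$ works for $\mathcal{D}_{|\sigma|}$ by means of {\em attempts}.
An attempt has a {\em witness} $x$, which is the stage of its creation, and a rational {\em size} $\varepsilon>0$.
Later it may {\em record} a stage $t_0$. Then it receives the $n$-plan of Lemma~\ref{lemma:plan} for
$n:=t_0-x+1$. Let $N$ be the number of moves of this plan. From then on the attempt proceeds alternately: it
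records a stage $t_1$, makes move $1$, records a stage $t_2$, makes move $2$, and so on.
It is {\em ready} if it has recorded some $t_j$ with $j\geq1$ and has not yet made move $j$.
It is {\em complete} if it has made move $N$. The positions of the plan stand for the blocks
\[ I_i:=\{x+i-1\} \quad (1\leq i\leq n), \qquad I_{n+j}:=\{t_{j-1}+1,\ldots,t_j\} \quad (j\geq1) . \]
To {\em make move $j$} at stage $s$ means to enumerate the elements of $I_i$ into $X_g$, for all $i\leq n+j$ and
all $g\notin\lambda^j_i$, and to enumerate the numbers $t_j+1,\ldots,s$ into all sets $X_g$.
The {\em thresholds} of the attempt are
\[ \theta_j:=q_x+\varepsilon+(j-1)\cdot\frac{\varepsilon}{N} \qquad (1\leq j\leq N) . \]
Note that $\theta_1$ is known before the plan is. If the attempt has made exactly $j-1$ moves and is not complete
then $\theta_j$ is its {\em next threshold}.

Initially all sets $X_g$ are empty. A node $\sigma$ {\em requires attention} at stage $s$ if it has no complete
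attempt and one of the following cases applies. When it {\em acts}, it follows the first case that applies.
\begin{enumerate}
\item[(A)]
{\em The next threshold of some attempt of $\sigma$ is at most $q_s$.}
Take the oldest such attempt and discard all younger attempts of $\sigma$. If this attempt is ready then it makes its next
move; otherwise discard it. If it becomes complete then discard all other attempts of $\sigma$.
\item[(B)]
{\em The stage $s$ is a $\sigma$-stage, the youngest attempt of $\sigma$ exists and is not ready, and either it has a plan
or its witness $x$ satisfies $\Phi_{|\sigma|}(X_Z;x)[s]=0$.}
This attempt records $s$.
\item[(C)]
{\em The stage $s$ is a $\sigma$-stage, and all attempts of $\sigma$ are ready.}
Let $k\geq0$ be their number. Create a new attempt of $\sigma$. Its size is the minimum of $2^{-k}$ and
of the numbers $(\theta-q_s)/3$, where $\theta$ ranges over the next thresholds of these $k$ attempts.
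\end{enumerate}
In stage $s$ we first discard all attempts of nodes to the right of $\pi_s$. Then the strongest node that requires
attention, if there is one, acts, and all attempts of weaker nodes are discarded.
This completes the construction.

For the verification note that in each stage at most one attempt is created, records, or moves, and that an
attempt enumerates only numbers between its witness and the current stage.
We call an attempt {\em permanent} if it is never discarded.

\begin{lemma}
\label{lemma:younger}
If an attempt $\att$ is created, records, or moves at stage $t$ then no attempt younger than $\att$ exists at the end of
stage $t$. Hence, from stage $t$ on, no attempt younger than $\att$ enumerates a number less than or equal to $t$.
\end{lemma}

\begin{proof}
A younger attempt that coexists with $\att$ cannot belong to a stronger node, since its creation would have discarded $\att$.
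If it belongs to a weaker node then it is discarded at stage $t$. Younger attempts of the same node are
discarded in Case (A) and do not exist in the Cases (B) and (C). Attempts created later have witnesses greater than $t$.
\end{proof}

\begin{lemma}
\label{lemma:permitting}
$X_G\leqT\alpha$.
\end{lemma}

\begin{proof}
When an attempt records $t_j$ with $j\geq1$, Case (A) does not apply, so $q_{t_j}<\theta_j$.
At the first stage $s$ with $q_s\geq\theta_j$ the attempt, if it still exists, moves or is discarded.
So move $j$ can be made only at this stage.

A number $t$ can be enumerated only by the finitely many attempts created up to stage $t$.
For each of them we find with oracle $\alpha$ a stage after which it does not move.
If $\theta_1>\alpha$ then it never moves. Otherwise we go to the first stage $s$ with $q_s\geq\theta_1$.
If it has no plan by then, it never moves. If it has one then we know all of its thresholds, and we wait until
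$(q_s)_s$ has passed those that are less than $\alpha$.
\end{proof}

The following lemma is the place where near computability is used.

\begin{lemma}
\label{lemma:true-path}
Every node $\sigma$ on the true path has a permanent attempt that either becomes complete or never receives a plan.
The node $\sigma$ acts only finitely often, and $\mathcal{D}_{|\sigma|}$ is satisfied.
\end{lemma}

\begin{proof}
We use induction on $|\sigma|$. The nodes to the left of $\sigma$ create only finitely many attempts altogether,
and each attempt causes only finitely many actions. So there is a stage $s_0$ from which on no node stronger than
$\sigma$ acts and $\pi_s$ is never to the left of $\sigma$. From then on $\sigma$ acts whenever it requires attention,
and its attempts are discarded only by its own actions in Case (A).

Suppose that the first assertion fails. Then $\sigma$ has no complete attempt after $s_0$, and every permanent attempt of
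$\sigma$ receives a plan. Hence, every permanent attempt of $\sigma$ is eventually ready forever.
Its final next threshold is never reached, so it is greater than $\alpha$.

We show that $\sigma$ has infinitely many permanent attempts. Suppose that it has exactly $k$.
Eventually they are its $k$ oldest attempts, they are ready, and they do not move any more.
From then on $\sigma$ creates a $(k+1)$-st attempt again and again. The sizes of these attempts have a common positive
lower bound $\varepsilon_0$, because the next thresholds of the $k$ permanent attempts exceed $\alpha$.
Each of them is discarded only after its first threshold has been reached.
So $(q_s)_s$ grows by $\varepsilon_0$ infinitely often, which is impossible.
Thus, there are infinitely many permanent attempts of $\sigma$, and by (C) their sizes tend to $0$.

Let $r(0)<r(1)<\ldots$ be the $\sigma$-stages, and let $\mu$ be as in Proposition~\ref{prop:HJ}.1.
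Call an attempt of $\sigma$ {\em certified} if there are $p$ and $s$ with $2\cdot2^{-p}<\varepsilon/N$ and
$s\geq\max\{s_0,r(\mu(p))\}$ such that the attempt exists and is ready at the end of stage $s$.
We claim that every certified attempt satisfies
\begin{equation}
\label{eq:certified}
 q_x<\alpha\leq q_x+2\varepsilon .
\end{equation}
The first inequality is clear. Suppose that $\alpha>q_x+2\varepsilon$. Let $\theta_j$ be the next threshold at the end of
stage $s$. Then $q_s<\theta_j<\alpha$. Let $s'>s$ be the first stage with $q_{s'}\geq\theta_j$, and choose $m$ with
$r(m)<s'\leq r(m+1)$. Then $m\geq\mu(p)$ and $q_{r(m)}<\theta_j$, hence,
\[ q_{r(m+2)} < \theta_j+\frac{\varepsilon}{N} \leq q_x+2\varepsilon . \]
The older attempts of $\sigma$ have not moved since stage $x$. By (C) their next thresholds are at least
$q_x+3\varepsilon$, so they are not reached up to stage $r(m+2)$. Therefore, our attempt makes move $j$ at stage $s'$.
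If $j<N$ then $\theta_{j+1}$ is not reached up to stage $r(m+2)$ either. As $r(m+2)$ is a $\sigma$-stage after $s'$,
the attempt is ready again at the end of this stage. Repeating the argument we see that it becomes complete,
which we have excluded. This proves \eqref{eq:certified}.

The certified attempts can be enumerated effectively, and all permanent attempts of $\sigma$ are among them.
So we can find certified attempts of arbitrarily small size. By \eqref{eq:certified} the number $\alpha$ is computable.
This contradiction proves the first assertion.

Let $\att$ be a permanent attempt as in the first assertion, with witness $x$.
By Lemma~\ref{lemma:younger} no older attempt moves after stage $x$.
If $\att$ never receives a plan then $\sigma$ does not act after stage $x$, the number $x$ enters none of the sets $X_g$,
and $\Phi_{|\sigma|}(X_Z;x)$ does not halt with value $0$.
If $\att$ becomes complete then $\sigma$ does not act afterwards, and $x\in X_a$ by (P3).
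By (P3) and Lemma~\ref{lemma:younger}, neither $\att$ nor a younger attempt changes a set $X_y$ with $y\in Z$ below $t_0$ from
stage $t_0$ on. So $\Phi_{|\sigma|}(X_Z;x)=0$. In both cases $\mathcal{D}_{|\sigma|}$ is satisfied.
\end{proof}

\begin{corollary}
\label{cor:untouched}
For every node $\tau$ on the true path there are infinitely many $\tau$-stages that lie in none of the sets $X_g$.
\end{corollary}

\begin{proof}
For infinitely many $i\geq|\tau|$ the functional $\Phi_i$ never halts. The node $\sigma$ of length $i$ on the true path
then has a permanent attempt without a plan. Its witness is a $\sigma$-stage, hence, a $\tau$-stage that is at least $i$.
We have just seen that it enters none of the sets.
\end{proof}

\begin{lemma}
\label{lemma:joins}
$X_g\leqT X_S$, for every rule $(S,g)$.
\end{lemma}

\begin{proof}
We claim: if $t$ enters $X_g$ at stage $s$ and $t<t'\leq s$ then $t'\in X_{g'}$ for some $g'\in S$.
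Let $t$ enter by move $j$ of some attempt. If $t'>t_j$ then $t'$ is enumerated into all sets.
Otherwise $t\in I_i$ and $t'\in I_{i'}$ with $i\leq i'\leq n+j$, and it suffices to show $S\not\subseteq\lambda^j_{i'}$.
As $t$ was not in $X_g$ before, there are two possibilities.
The first one is that $i=i'=n+j$ and that $g$ is missing from the appended label. This label is closed, so it does not include $S$.
The second one is that the move performs a cut $(g,i_0)$ with $i_0\leq i$. Then either $i'>i_0$, or $t$ and $t'$ both lie in
$I_{i_0}$, which forces $i_0>n$. So (P1) applies. This proves the claim.

Given $t$, we search with oracle $X_S$ for a number $t'>t$ that lies in no $X_{g'}$ with $g'\in S$.
There is one by Corollary~\ref{cor:untouched}. By the claim, $t\in X_g$ if, and only if, $t\in X_g[t']$.
\end{proof}

\begin{lemma}
\label{lemma:meets}
All requirements $\mathcal{M}_k$ are satisfied.
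\end{lemma}

\begin{proof}
Let $(y,F,(p_e)_{e\in F})$ be the triple of $\mathcal{M}_k$, and assume that the functions $\Phi_{p_e}(X_{W_{y,e}})$
are total and equal. Let $\tau$ be the node of length $k$ on the true path. As $\ell_k$ tends to $\infty$, the node $\tau0$ is on
the true path. Choose a stage $s_0$ from which on no node stronger than $\tau0$ acts.

Given $m$, we search with oracle $X_{W_{y,F}}$ for a $\tau0$-stage $t\geq s_0$ with $\ell_k(t)>m$ that lies in no $X_g$ with
$g\in W_{y,F}$. There is one by Corollary~\ref{cor:untouched}. At every $\tau0$-stage $s\geq t$ the computations on
input $m$ have a common value. It suffices to show that this is always their value at stage $t$, since for large $s$ it is the
true value. This follows by induction on $s$ from the following claim:
\begin{quote}
for every $\tau0$-stage $s>t$ there are an $e\in F$ and a $\tau0$-stage $t'$ with $t\leq t'<s$ such that
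$W_{y,e}$ is stable below $t'$ from $t'$ to $s$.
\end{quote}
If no attempt with witness at most $t$ moves in the stages $t,\ldots,s-1$ then we take $t':=t$ and any $e\in F$.
Otherwise let $\att$ be the oldest attempt that moves in these stages. Its witness is at most $t$.
Its node is not stronger than $\tau0$. Nor is it to the right of $\tau0$, because such attempts are discarded at the beginning of stage $t$
and are not created in stage $t$. So its node extends $\tau0$, and all stages recorded by $\att$ are $\tau0$-stages.

Let move $j$ be the last move of $\att$ before stage $s$. It is made at a stage that is at least $t$.
Since $t\notin X_y$, we have $t\leq t_j$. So $t\in I_i$ for some $i\leq n+j$, and $W_{y,F}\subseteq\lambda^j_i$ by the choice of $t$.
By (P2) there are an $e\in F$ and a $j'$ with $0\leq j'\leq j$, $n+j'\geq i$, and
\begin{equation}
\label{eq:witness}
 W_{y,e}\subseteq\lambda^j_{n+j'} .
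\end{equation}
Let $t':=t_{j'}=\max I_{n+j'}$. This is a $\tau0$-stage with $t\leq t'<s$.

Consider the stages $t',\ldots,s-1$. In them no attempt older than $\att$ moves, and by Lemma~\ref{lemma:younger} no younger
attempt enumerates a number below $t'$. The attempt $\att$ itself makes only moves $j''$ with $j'\leq j''\leq j$.
If such a move puts a new number below $t'$ into a set $X_g$ then either $j''=j'$ and $g$ is missing from the appended label,
or the move performs a cut $(g,i_0)$ with $i_0\leq n+j'$. In both cases $g\notin\lambda^j_{n+j'}$.
By \eqref{eq:witness} we obtain $g\notin W_{y,e}$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nontrivial}]
The construction is effective, so the sets $X_g$ are c.e. They form a solution by Lemmas~\ref{lemma:joins} and~\ref{lemma:meets}.
It is nontrivial by Lemma~\ref{lemma:true-path}, and $X_G\leqT\alpha$ by Lemma~\ref{lemma:permitting}.
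\end{proof}

\section{Outlook}

Our quasilattices leave many meets unspecified. So Theorem~\ref{theorem:main} does not settle whether the embedding problem
for finite lattices, in which all meets have to be preserved, is decidable.
It would also be interesting to determine the exact complexity of the $\forall\exists$-theory of $\RR$.
The proof given here shows that the halting problem is many-one reducible to it.

\end{document}
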